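\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\newtheorem{Definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Pu}{\Phi^{\uparrow}}
\newcommand{\Pd}{\Phi^{\downarrow}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Chaos in the Boltzmann equation with steady inflow]{Chaos near vacuum in the Boltzmann equation with steady inflow}
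\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard-sphere Boltzmann equation without external force in an arbitrary smooth bounded convex domain, with a time-independent incoming distribution. We show that every finite-dimensional vector field pointing into a ball is realized by this problem, up to an arbitrarily small error in the vector field, for all positive times and for an open set of initial data. There are also boundary data with arbitrarily many stationary solutions, and boundary data with positive topological entropy and infinitely many periodic orbits. The data are smooth and compactly supported in velocity, and their density can be made arbitrarily small in $L^p$ for any given $p<\infty$. They consist of thin, oppositely directed beams which scatter each other in sharp fronts. The particles leaving one front attenuate the beams feeding the others, and we prove that the resulting slow motion of the fronts obeys an explicit ordinary differential equation.
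\end{abstract}

\keywords{Boltzmann equation, inflow boundary condition, non-equilibrium steady state, realization of vector fields, topological entropy}
\subjclass[2020]{Primary: 35Q20, 35B40; Secondary: 37B40, 76P05}
\maketitle

\section{Introduction}

The Boltzmann equation is the basic model of a dilute gas. In an isolated gas the entropy is monotone and drives the system towards equilibrium. A gas that exchanges particles with its surroundings has in general no such Lyapunov functional. It is then a basic question whether constant external conditions lead to a stationary state, and whether this state is unique.

We consider hard spheres in a bounded domain $\Omega\subset\R^3$. Particles that reach the boundary leave the system, and new ones enter with a prescribed distribution $g$. The density $F(t,x,v)\ge0$ solves
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q^+(F,F)-\nu[F]F\quad\text{in }\Omega\times\R^3,\qquad F=g(x,v)\quad\text{on }\Sigma_-,
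\end{equation}
where $\Sigma_-$ is the set of $(x,v)\in\partial\Omega\times\R^3$ with $v$ pointing into $\Omega$. The collision frequency is $\nu[F](v)=\int|v-v_*|F(v_*)\,dv_*$, and the gain term is defined by
\begin{equation}\label{gain}
\int Q^+(G,H)\zeta\,dv=\iint|v-v_*|G(v)H(v_*)\int_{S^2}\zeta\Big(\frac{v+v_*}2+\frac{|v-v_*|}2\,\omega\Big)\frac{d\omega}{4\pi}\,dv\,dv_*.
\end{equation}
We ask which long-time behavior is possible for \eqref{BE}. Our answers hold in every smooth bounded convex domain and for arbitrarily small total influx of mass and energy. They are formulated in Section~\ref{sec:results}.
\begin{itemize}
\item Theorem~\ref{thm:real} shows that, for suitable $g$, finitely many averages of the momentum density follow any prescribed dissipative vector field up to a small error. In particular, an open set of solutions may fail to converge.
\item Theorem~\ref{thm:steady} provides data $g$ with arbitrarily many stationary solutions.
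\item Theorem~\ref{thm:chaos} provides data $g$ with a topological horseshoe, infinitely many periodic orbits and positive topological entropy.
\end{itemize}

Boundary value problems for the Boltzmann equation are well understood close to a Maxwellian in weighted $L^\infty$ norms. See \cite{Guo,CHKS} for inflow data, \cite{EGKM,DHWZ,Medina} for reflecting walls, and the review \cite{EM}. For large inflow data, stationary solutions were constructed in \cite{AN02} under a truncation of small velocities. Their uniqueness and stability away from equilibrium are a recognized difficulty, cf.\ the introduction of \cite{CELMM}. The closest results to ours are those of Arkeryd and Nouri \cite{AN05,AN06}, who found multiple stationary solutions with given inflow between two rotating cylinders at small Knudsen number. Stable convection rolls under gravity were obtained in \cite{AEMN}. Time-periodic solutions are known under time-periodic forcing, e.g.\ \cite{DuanNi}, and, since Boltzmann, in a harmonic potential. For the Navier--Stokes equations with a steady force, chaos was recently established by a computer-assisted proof \cite{Cadiot}. We know of no published example of a non-stationary periodic or chaotic solution of \eqref{BE}.

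Our proofs do not use a hydrodynamic limit. Several of their ingredients have precedents. Thin beams acting through the loss term produce ill-posedness in \cite{CH,CGSZ}. Cold opposite jets in fine stripes, and a splitting into cold and scattered particles, are used in \cite{OAI} to prove non-uniqueness for a Cauchy problem. There the opposite jets occupy different stripes, while here they meet head-on. The reduction of front dynamics to a neural network, and the realization of vector fields by networks of low rank, belong to the method of Vakulenko and coauthors \cite{Vak,GV,Waves}. Finally, our stationary fronts are pinned at the zeros of an effective velocity. For solitary waves under a weak non-variational perturbation this principle appears in \cite{BPR}.

\section{Main results}\label{sec:results}

For a function of the velocity we write $\|G\|:=\int e^{|v|^2}|G(v)|\,dv$. We denote by $\mathcal X$ the space of functions on $\Omega\times\R^3$ with finite norm $\sup e^{2|v|^2}|F|$. Suprema and inequalities involving measurable functions are understood up to null sets.

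\begin{Definition}\label{def:sol}
(i) A boundary datum $g$ is \emph{admissible} if it is the restriction to $\Sigma_-$ of a nonnegative $C^\infty$ function on $\R^3\times\R^3$ that vanishes for $|v|\ge3$.

(ii) A \emph{solution} is a function that satisfies \eqref{BE} along almost every characteristic and obeys $0\le F(t,x,v)\le\bar F(v)$ for some $\bar F$ with $e^{|v|^2}\bar F\in L^1\cap L^\infty$.

(iii) We call $g$ \emph{$(p,\eta)$-small} if $x\mapsto\|g(x,\cdot)\|$ has norm at most $\eta$ in $L^p(\partial\Omega)$. We call $F$ \emph{$(p,\eta)$-small} if $x\mapsto\|F(t,x,\cdot)\|$ has norm at most $\eta$ in $L^p(\Omega)$ for all $t$.

(iv) A \emph{momentum observable} is a map $\Pi F=y_*+\int_\Omega\mathsf P(x)\int vF\,dv\,dx$ with $y_*\in\R^m$ and $\mathsf P\in L^\infty(\Omega,\R^{m\times3})$.
\end{Definition}

Solutions are uniquely determined by their initial values, see Appendix~\ref{appA}. We use the following assumptions.
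\begin{itemize}
\item[(A1)] $\Omega\subset\R^3$ is a bounded convex domain with smooth boundary.
\item[(A2)] $X:\R^m\to\R^m$ is locally Lipschitz, $B\subset\R^m$ is a closed ball centered at $0$, and $X(y)\cdot y<0$ on $\partial B$.
\end{itemize}
The realization result reads as follows.

\begin{Theorem}\label{thm:real}
Assume (A1) and (A2), and let $1\le p<\infty$ and $\eta>0$. There are an admissible $(p,\eta)$-small datum $g$, a time scale $T>0$, a momentum observable $\Pi$ and, for each $y_0\in B$, an open ball $\mathcal U(y_0)\subset\mathcal X$ of nonnegative functions with the following property. Every $F_0\in\mathcal U(y_0)$ is the initial value of a global $(p,\eta)$-small solution $F$ of \eqref{BE}, and there is a Lipschitz curve $y:[0,\infty)\to B$ with $y(0)=y_0$ such that
\begin{equation}\label{pseudo}
|y'(\tau)-X(y(\tau))|\le\eta\quad\text{for a.e. }\tau\ge0,\qquad |\Pi F(T\tau)-y(\tau)|\le\eta\quad\text{for all }\tau\ge0.
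\end{equation}
\end{Theorem}

\begin{Remark}
Take $X(y)=(-y_2,y_1)+(1-|y|^2)y$, the disc $B$ of radius $2$, and $|y_0|=1$. For small $\eta$ the curve $y$ stays near the unit circle and winds around it forever. Hence no solution starting in the open set $\mathcal U(y_0)$ converges as $t\to\infty$, even weakly.
\end{Remark}

The next two theorems give exact stationary, periodic and chaotic solutions.

\begin{Theorem}\label{thm:steady}
Assume (A1), and let $1\le p<\infty$, $\eta>0$ and $J\in\N$. There is an admissible $(p,\eta)$-small datum $g$ for which \eqref{BE} has at least $J$ distinct $(p,\eta)$-small stationary solutions.
\end{Theorem}

\begin{Theorem}\label{thm:chaos}
Assume (A1), and let $1\le p<\infty$ and $\eta>0$. There are an admissible $(p,\eta)$-small datum $g$ and a weakly compact set $\mathcal A\subset L^2(\Omega\times\R^3)$ on which \eqref{BE} generates a weakly continuous semiflow of $(p,\eta)$-small solutions, such that the following holds.
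\begin{itemize}
\item[(i)] There are a momentum observable $\Pi$, disjoint compact sets $\mathcal D_0,\mathcal D_1\subset\R^3$ and $T>0$ with this property. For every $(j_l)\in\{0,1\}^\Z$ there are a solution $F:\R\to\mathcal A$ and times $t_l$ with $|t_{l+1}-t_l-T|\le T/10$ and $\Pi F(t_l)\in\mathcal D_{j_l}$. If $(j_l)$ is periodic, then $F$ can be chosen periodic.
\item[(ii)] The semiflow on $\mathcal A$ has positive topological entropy and infinitely many non-stationary periodic orbits.
\end{itemize}
\end{Theorem}

\begin{Remark}
The choice $p=1$ makes the mass and the energy of the gas arbitrarily small. The Knudsen number formed with the mean density is thus arbitrarily large. Smallness of the density in $L^p$, $p<\infty$, implies neither uniqueness of stationary solutions nor convergence to one of them.
\end{Remark}

In summary, a steady inflow can sustain arbitrarily complicated finite-dimensional motion. Our methods are topological, and we do not claim that there is a smooth invariant manifold or that $\mathcal A$ is hyperbolic. The data $g$ are strongly concentrated in position and velocity. We leave open whether the results persist for inflow data that are local Maxwellians with temperatures in a prescribed compact range.

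\section{Construction of the boundary data}\label{sec:data}

Two dense beams of equal strength that enter a chord of $\Omega$ from its two ends scatter each other in a thin layer, which we call a \emph{front}. To leading order the front can sit anywhere on the chord. If one beam is slightly attenuated on its way, the front drifts towards the entrance of that beam. Each front is also an isotropic source of particles of unit speed, and these attenuate all other beams. We first describe the resulting equation of motion.

\subsection{The front system}

Let $L(s)=P+se$ be an oriented line with $P\in\Omega$ and $|e|=1$, and let $(s^-,s^+)=\{s:L(s)\in\Omega\}$. By convexity $L$ meets $\partial\Omega$ transversally. For $y\notin L$ put $\omega=(L(s)-y)/|L(s)-y|$ and
\begin{equation}\label{K}
K(L;\sigma,y):=\frac1{8\pi}\int_\sigma^{s^+}\frac{|e+\omega|}{|L(s)-y|^2}\,ds-\frac1{8\pi}\int_{s^-}^\sigma\frac{|e-\omega|}{|L(s)-y|^2}\,ds.
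\end{equation}
This function is decreasing in $\sigma$. Using the angle between $\omega$ and $e$ as variable, we find
\begin{equation}\label{fullline}
\int_\R\frac{|e\pm\omega|}{|L(s)-y|^2}\,ds=\frac4{\dist(y,L)}.
\end{equation}
A \emph{configuration} consists of pairwise disjoint lines $L_i(s)=P_i+se_i$ of this kind, weights $\lambda_i>0$ and numbers $b_i\in\R$, $i=1,\dots,N$. Its \emph{front field} on $\prod_i(s_i^-,s_i^+)$ is
\begin{equation}\label{Z}
Z_i(z):=-z_i+b_i+\lambda_i\Gamma_i(z_i)+\sum_{j\ne i}\lambda_jK(L_i;z_i,L_j(z_j)),
\end{equation}
where $\Gamma_i(s):=\frac1{4\pi}\big(\frac1{s-s_i^-}-\frac1{s_i^+-s}\big)$. The following finite-dimensional statement is proved in Appendix~\ref{appB}.

\begin{Proposition}\label{prop:net}
Assume (A1) and (A2), and let $\eta>0$. There are a configuration, numbers $\mu,\gamma_0\in(0,1)$, an affine map $Y:\R^N\to\R^m$, a linear map $\iota:\R^m\to\R^N$ with $Y(z+\iota y)=Y(z)+y$, and a nonempty compact convex set $\cQ_0\subset\{Y=0\}$ with the following properties. The set $\cQ:=\cQ_0+\iota B$ lies in $\prod_i(s_i^-,s_i^+)$. Every Lipschitz curve that starts in $\cQ$ and satisfies $|z'-Z(z)|_\infty\le\gamma_0$ remains in $\cQ$ and satisfies $|Y(z)'-\mu X(Y(z))|\le\mu\eta$.
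\end{Proposition}

\subsection{Bundles of beams}

Fix the objects of Proposition~\ref{prop:net} and put $d=\operatorname{diam}\Omega$. We use five parameters, chosen in this order:
\[
\rho\ \text{small},\qquad n\ \text{large},\qquad w\ \text{small},\qquad\kappa\ \text{small},\qquad\theta\ \text{small}.
\]
Each may depend on all earlier ones, and every statement below is meant for such a choice. We set
\begin{equation}\label{scales}
\eps:=n^{-\max\{4,2p\}},\qquad\phi:=\eps/n,\qquad\delta:=n^{-1/2}.
\end{equation}
Constants $C$, and those in $O(\cdot)$, do not depend on $n,w,\kappa,\theta$. Except in Lemma~\ref{lem:sync} they may depend on $\rho$.

Near $L_i$ we write $x=P_i+se_i+x^\perp$ with $x^\perp\perp e_i$. In the plane $e_i^\perp$ take a square of side $\rho$ centered at $0$, and let $e_i'$ be the direction of one side. Divide it into $M=(\rho/w)^2\in\N$ squares of side $w$, with centers $x_k^\perp$. Let $R_k$ be the rectangle centered at $x_k^\perp$ with side $\lambda_i\phi w/\rho^2$ in the direction $e_i'$ and other side $w/2$. Then
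\begin{equation}\label{area}
2n|R_k|=\eps\lambda_i/M.
\end{equation}
For $h=0,\dots,4$ let $R_k^h$ be the concentric dilate of $R_k$ by the factor $1+h\kappa$, and let $E_k^h:=\{x\in\Omega:x^\perp\in R_k^h\}$. We call $E_k^4$ a \emph{cell} of the \emph{bundle} $i$. The cells are pairwise disjoint, and $E$ denotes their union.

The letters $k,l$ will label the $NM$ cells, and $i,j$ their respective bundles. The axis of the cell $k$ is $\ell_k(s)=P_i+se_i+x_k^\perp$, and its chord is $(s_k^-,s_k^+)$.

Choose $c_i^\pm\ge0$ with $2b_i=s_i^++s_i^-+c_i^--c_i^+$. Choose $\chi_k\in C_c^\infty(R_k^3,[0,1])$ with $\chi_k=1$ on $R_k^2$. Let $\varphi_\theta$ be a smooth probability density which is positive exactly on $\{|v|<\theta\}$. Let $g_0\ge0$ be smooth, radial and supported in $2\le|v|\le3$, with $\nu[g_0]=1$ on $S^2$. The boundary datum is
\begin{equation}\label{g}
g(x,v):=\eps g_0(v)+n\sum_k\chi_k(x^\perp)\sum_\pm e^{-\eps c_i^\pm}\varphi_\theta(v\mp e_i).
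\end{equation}
It is admissible. It is also $(p,\eta)$-small, since the beams cover a part of $\partial\Omega$ of area $O(\phi)$ and $n\phi^{1/p}\le1/n$.

\subsection{Synchronization within a bundle}

Each cell will carry its own front, at a position $\sigma_k$. These positions will follow the vector field
\begin{equation}\label{cZ}
\cZ_k(\sigma):=-\sigma_k+\tfrac12(s_k^++s_k^-+c_i^--c_i^+)+\sum_{l\ne k}\frac{\lambda_j}MK(\ell_k;\sigma_k,\ell_l(\sigma_l)).
\end{equation}
Let $\bar\sigma_i$ be the mean of the $\sigma_k$ over the bundle $i$, and write $Y(\sigma):=Y(\bar\sigma)$.

\begin{Lemma}\label{lem:sync}
There is a constant $C_1$ such that the following holds for small $\rho$ and $M\ge1/\rho$. Let
\[
\cP:=\{\sigma\in\R^{NM}:\ \bar\sigma\in\cQ,\ \ |\sigma_k-\sigma_l|\le C_1\rho\text{ for }k,l\text{ in the same bundle}\}.
\]
Every Lipschitz curve that starts in $\cP$ and satisfies $|\sigma'-\cZ(\sigma)|_\infty\le\rho$ remains in $\cP$ and satisfies $|Y(\sigma)'-\mu X(Y(\sigma))|\le\mu\eta$.
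\end{Lemma}

\begin{proof}
Fix compact intervals $I_i\subset(s_i^-,s_i^+)$ such that $\cQ$ lies in the interior of $\prod I_i$. We argue as long as $\sigma_k\in I_i$ for all $k$.

Let $k\ne l$ lie in the same bundle. Let $K_{kl}$ be the expression $K(\ell_k;\sigma_k,\ell_l(\sigma_l))$ with $s_k^\pm$ replaced by $\pm\infty$. The reflection $s\mapsto2\sigma_l-s$ interchanges the two integrands in \eqref{K}, so
\[
K_{kl}=-\frac1{8\pi}\int_{2\sigma_l-\sigma_k}^{\sigma_k}\frac{|e_i-\omega|}{|\ell_k(s)-\ell_l(\sigma_l)|^2}\,ds.
\]
Hence $K_{lk}=-K_{kl}$, and $K_{kl}\le0$ if $\sigma_k\ge\sigma_l$. On the two added half-lines the integrands equal $(2+O(\rho))(s-\sigma_l)^{-2}$. This gives $K(\ell_k;\sigma_k,\ell_l(\sigma_l))=K_{kl}+\Gamma_i(\sigma_l)+O(\rho)$. For cells in different bundles, $K$ is Lipschitz in all its arguments. Writing $l\in j$ for the cells of the bundle $j$ and $K_{kk}=0$, we obtain
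\[
\sigma_k'=-\sigma_k+b_i+\frac{\lambda_i}M\sum_{l\in i}\big(K_{kl}+\Gamma_i(\sigma_l)\big)+\sum_{j\ne i}\frac{\lambda_j}M\sum_{l\in j}K(L_i;\sigma_k,L_j(\sigma_l))+O(\rho).
\]

Compare this identity for the largest and the smallest $\sigma_k$ in the bundle. By the sign of $K_{kl}$ and the monotonicity of $K$, their difference $o_i$ satisfies $o_i'\le-o_i+C_1\rho$ for some $C_1$. So the bound $o_i\le C_1\rho$ persists. When we average over $k\in i$, the terms $K_{kl}$ cancel, and $|\bar\sigma'-Z(\bar\sigma)|_\infty\le C\rho\le\gamma_0$. Proposition~\ref{prop:net} gives $\bar\sigma\in\cQ$ and the estimate for $Y$. In particular, $\sigma_k$ never reaches $\partial I_i$.
\end{proof}

\section{Proof of the realization result}\label{sec:real}

We first set up a global semiflow and state three lemmas on the beams. Theorem~\ref{thm:real} is deduced from them in Section~\ref{sec:pfreal}, and the lemmas are proved in Sections~\ref{sec:att}--\ref{sec:emit}.

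\subsection{Preliminary notes}

Write $D=\partial_t+v\cdot\nabla_x$. Let $\tau_b(x,v)\le d/|v|$ be the backward exit time from $\Omega$, and let $g^\sharp(x,v)=g(x-\tau_bv,v)$. We split $F=U+f$ into uncollided and scattered particles:
\begin{equation}\label{split}
DU=-\nu[F]U,\quad U|_{\Sigma_-}=g;\qquad Df=Q^+(F,F)-\nu[F]f,\quad f|_{\Sigma_-}=0.
\end{equation}
Put
\[
\bar g_i:=n\sum_\pm\varphi_\theta(\cdot\mp e_i),\quad\bar g:=\sum_i\bar g_i,\quad q:=\sum_iQ^+(\bar g_i,\bar g_i),\quad\nu_0:=\eps e^{-n^2d}\min\nu[g_0]>0.
\]
Then $\|\bar g\|\le Cn$, and $q$ is supported in $\{||v|-1|\le3\theta\}$. Since $\theta$ is small, the beam part of $g^\sharp$ vanishes outside $E$.

The bundle $i$ lies in a $w$-periodic family of slabs of thickness $C\phi w$ normal to $e_i'$. Let $\mathcal B:=\bigcup_i\{v:|v\cdot e_i'|<w\}$. A free particle with velocity $v\notin\mathcal B$ therefore spends at most the time $C\phi(1+|v|^{-1})$ in $E$. Define $W_0:=\min\{d/|v|,1/\nu_0\}$, and
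\[
W:=\min\{W_0,\,C\phi(1+|v|^{-1})\}\ \text{ outside }\mathcal B,\qquad W:=W_0\ \text{ on }\mathcal B.
\]
We may assume $w\le\nu_0\phi$. The collision estimates \eqref{coll} in Appendix~\ref{appA} then give
\[
\|W_0Q^+(G,H)\|\le C\|G\|\|H\|,\qquad\|WQ^+(G,H)\|\le C\phi\|G\|\|H\|.
\]
Let $h_0:=\eps^2e^{-2|v|^2}$. The contraction principle on a ball of radius $Cn\eps$ yields a function $\bar h(v)\ge0$ with
\begin{equation}\label{hbar}
\bar h=\eps g_0+Wq+\bar r,\qquad\bar r:=h_0+2WQ^+(\bar g,\bar h)+W_0Q^+(\bar h,\bar h),
\end{equation}
and
\begin{equation}\label{hbounds}
\|\bar h\|\le Cn\eps,\qquad\|\bar r\|\le Cn^2\eps^2.
\end{equation}
Set
\[
\hat f(x,v):=h_0+\int_0^{\tau_b}e^{-\nu_0\tau}\Big(1_E(x-\tau v)\big(q+2Q^+(\bar g,\bar h)\big)+Q^+(\bar h,\bar h)\Big)d\tau\ \le\ Wq+\bar r.
\]
Our state space is the convex set
\[
\cC:=\{u=(U,f):\ \eps g_0e^{-n^2\tau_b}\le U\le g^\sharp,\ \ 0\le f\le\hat f\}
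\]
with the weak topology of $L^2$. For $u\in\cC$ we have $F\le\bar g_i+\bar h$ in the cells of the bundle $i$, and $F\le\bar h$ outside $E$. Since $|E|\le C\phi$, all such $F$ are $(p,\eta)$-small. The next lemma is proved in Appendix~\ref{appA}.

\begin{Lemma}\label{lem:flow}
The function $\bar F:=\bar g+\bar h$ satisfies $e^{|v|^2}\bar F,\ e^{|v|^2}Q^+(\bar F,\bar F)\in L^1\cap L^\infty$. The set $\cC$ is compact and metrizable, and \eqref{split} generates a continuous semiflow on it. If initial states converge in $\cC$, then the velocity averages of the solutions converge strongly in $L^2((0,t)\times\Omega)$ for every $t$.
\end{Lemma}

Consider a trajectory in $\cC$. In the cell $k$ and for $v\in V^\pm:=\{|v\mp e_i|<\theta\}$ we define $a^\pm\in[0,1]$ and $\nu^\pm$ by
\[
U=n\varphi_\theta(v\mp e_i)\,a^\pm,\qquad\nu[F]=2n\langle a^\mp\rangle+\nu^\pm.
\]
Here $\langle\cdot\rangle$ is the average over $V^\pm$ with weight $\varphi_\theta(v\mp e_i)$. The beams contribute $O(n\theta)$ to $\nu^\pm$, so \eqref{hbounds} gives
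\begin{equation}\label{beam}
Da^\pm=-\big(2n\langle a^\mp\rangle+\nu^\pm\big)a^\pm,\qquad|\nu^\pm|\le Cn\eps.
\end{equation}

The \emph{emission rate} is $S:=4n^2\langle a^+\rangle\langle a^-\rangle$. We extend it by zero outside $[0,\infty)\times E$ and fix a Borel representative with $0\le S\le4n^21_E$. If the emitted particles fly freely with unit speed, they produce on $\ell_k$ the collision frequencies
\[
\mathcal N_k^\pm(t,s):=\frac1{4\pi}\int\frac{|e_i\mp\omega|}{|\ell_k(s)-y|^2}\,S\big(t-|\ell_k(s)-y|,y\big)\,dy,\qquad\omega=\frac{\ell_k(s)-y}{|\ell_k(s)-y|}.
\]
Polar coordinates and the bound for the time spent in $E$ give $0\le\mathcal N_k^\pm\le Cn^2(\phi+w)\le Cn\eps$. The corresponding attenuations of the two beams are
\begin{align*}
\alpha_k^+(\xi,s)&:=\eps c_i^++\int_{s_k^-}^s\big(\eps+\mathcal N_k^+(\xi+s',s')\big)ds',\\
\alpha_k^-(\xi,s)&:=\eps c_i^-+\int_s^{s_k^+}\big(\eps+\mathcal N_k^-(\xi-s',s')\big)ds'.
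\end{align*}
They satisfy
\begin{equation}\label{mono}
\eps\le\pm\partial_s\alpha_k^\pm\le Cn\eps.
\end{equation}

Let $y$ have axial coordinate $s_y$ and distance $r$ from $\ell_k$. We substitute $t'=\xi+s'-|\ell_k(s')-y|$, for which $dt'/ds'=1-\omega\cdot e_i$. The term with $\mathcal N_k^+$ in $\alpha_k^+(\xi,s)$, $s\ge s_k^-$, becomes $\iint GS\,dt'dy$, where
\begin{equation}\label{G}
G(t',y)=\frac{\zeta}{\pi(\zeta^2+r^2)^{3/2}}\,1_{\{t_1(y)<t'<t_2(y)\}},\qquad\zeta=\xi+s_y-t'.
\end{equation}
The functions $t_1,t_2$ are $1$-Lipschitz, $\zeta>0$ on the support of $G$, and $\int G\,dt'\le1/(\pi r)$. A symmetric formula holds for $\alpha_k^-$. Thus $\alpha_k^\pm$ is continuous and depends on $S$ through an integrable kernel.

Given $\sigma_k(0)$, we define the \emph{front position} $\sigma_k(t)$ by
\begin{equation}\label{ode}
\dot\sigma_k=0\quad\text{for }t<6d,\qquad\dot\sigma_k=\tfrac12(\alpha_k^--\alpha_k^+)(t,\sigma_k)\quad\text{for }t>6d.
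\end{equation}
By \eqref{mono} this equation has a unique global solution, and $|\dot\sigma_k|\le Cn\eps$ while $\sigma_k$ lies in the chord. By Lemma~\ref{lem:flow} and \eqref{G}, $\sigma(t)$ depends continuously on $(t,\sigma(0),u(0))$.

The first of the three lemmas says that $\alpha_k^\pm$ is the true attenuation up to a very small error.

\begin{Lemma}\label{lem:att}
For $t\ge4d$, $x\in E_k^1$ and $v\in V^\pm$,
\[
\eps c_i^\pm+\int_0^{\tau_b}\nu^\pm(t-\tau,x-\tau v,v)\,d\tau=\alpha_k^\pm(t\mp s,s)+O(n^2\eps^2).
\]
\end{Lemma}

To describe fronts, put
\[
\Phi(\psi):=\frac1{1+e^\psi},\qquad\Pu:=\min\{1,(1+\eps^2)\Phi\},\qquad\Pd:=(\Phi-\eps^4)_+.
\]
Fix smooth functions $H_k(x^\perp)\in[0,4d]$ with $H_k=0$ on $R_k$ and $H_k=4d$ outside $R_k^1$.

\begin{Definition}\label{def:front}
A state in $\cC$ has a \emph{front of width $\Delta$ at $\sigma_k$} in the cell $k$ if, in this cell and for both signs,
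\[
e^{-1/n}\,\Pd\big(2n(\pm(s-\sigma_k)+\Delta+H_k)\big)\le a^\pm\le e^{1/n}\,\Pu\big(2n(\pm(s-\sigma_k)-\Delta-H_k)\big).
\]
For $\sigma\in\cP$, the set of states with a front of width $\delta$ at $\sigma_k$ in every cell is denoted by $\cK(\sigma)$.
\end{Definition}

These inequalities hold automatically outside $E_k^1$, and everywhere if $\Delta=4d$. In the next two lemmas we assume that the $\sigma_k$ keep a distance from $s_k^\pm$ which is bounded below independently of $n$. This is the case in a fixed neighborhood of $\cP$.

\begin{Lemma}\label{lem:front}
Let $u(0)$ have a front of width $\Delta_0\in[\delta,4d]$ at $\sigma_k(0)$ in the cell $k$. Then for $t\ge4d$ the state $u(t)$ has a front of width $\max\{\delta,\frac{11}{10}\Delta_0e^{-\eps t/2}\}$ at $\sigma_k(t)$. For $t<4d$ the same holds with $e^{\pm2/n}$ in place of $e^{\pm1/n}$.
\end{Lemma}

\begin{Lemma}\label{lem:emit}
Let $\xi\ge6d$ and $\sigma\in\R^{NM}$. Suppose that for all $t\in[\xi-2d,\xi+d]$ the state $u(t)$ has a front of width $2\delta$ at $\sigma_l$ in every cell $l$. Then for all $k$,
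\[
\Big|\frac1{2\eps}(\alpha_k^--\alpha_k^+)(\xi,\sigma_k)-\cZ_k(\sigma)\Big|\le\rho.
\]
\end{Lemma}

\subsection{Proof of Theorem~\ref{thm:real}}\label{sec:pfreal}

Let $T:=1/(\eps\mu)$. Define the momentum observable $\Pi F:=Y(\hat\sigma)$, where
\[
\hat\sigma_k:=\frac{s_k^++s_k^-}2+\frac1{2n|R_k|}\int_{E_k^0}\int(v\cdot e_i)F\,dv\,dx.
\]
Suppose that there is a front of width $2\delta$ at $\sigma_k$, possibly with the factors $e^{\pm2/n}$. Then the inner integral is $n+O(1)$ for $s<\sigma_k-3\delta$, it is $-n+O(1)$ for $s>\sigma_k+3\delta$, and it is $O(n)$ in between. If this holds in all cells, then
\begin{equation}\label{obs}
\Pi F=Y(\sigma)+O(\delta).
\end{equation}

Let $\sigma(0)\in\cP$ and $u(0)\in\cK(\sigma(0))$. We claim that
\begin{equation}\label{invariance}
\sigma(t)\in\cP\ \text{ for }t\ge0,\qquad u(t)\in\cK(\sigma(t))\ \text{ for }t\ge T/2,
\end{equation}
and that \eqref{pseudo} holds with $y(\tau):=Y(\sigma(6d+T\tau))$.

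Suppose that $\sigma(t)\in\cP$ on $[0,t_*]$ for some $t_*\ge6d$. This is true for $t_*=6d$. During a time interval of length $3d$ the positions move by only $O(n\eps)$, which is much less than $\delta$. Hence Lemma~\ref{lem:front} applies up to the time $t_*+2d$. It shows that the hypothesis of Lemma~\ref{lem:emit} holds with $\sigma=\sigma(\xi)$ for $6d\le\xi\le t_*+d$. On this interval $|\eps^{-1}\dot\sigma-\cZ(\sigma)|_\infty\le\rho$, and Lemma~\ref{lem:sync} gives $\sigma(t)\in\cP$ up to the time $t_*+d$.

By induction $\sigma(t)\in\cP$ for all $t$, and Lemma~\ref{lem:sync} gives the first inequality in \eqref{pseudo}. The second one follows from \eqref{obs}. The rest of \eqref{invariance} follows from Lemma~\ref{lem:front}, since $\frac{11}{10}e^{-1/4}<1$.

Finally let $y_0\in B$, and pick $\sigma\in\cP$ with $Y(\sigma)=y_0$. Let $U_0$ be obtained from $g^\sharp$ by multiplying it with $\Phi(\pm2n(s-\sigma_k))$ on $E_k^4\times V^\pm$. Then $(U_0,f_0)\in\cK(\sigma)$ whenever $0\le f_0\le h_0$. So we can take for $\mathcal U(y_0)$ the ball in $\mathcal X$ of radius $\eps^2/2$ about $U_0+h_0/2$. \qed

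\subsection{Proof of Lemma~\ref{lem:att}}\label{sec:att}

We treat the sign $+$.

\emph{Step 1: Only particles scattered once matter.} Let $U^\pm$ be the two beams in the cell containing $x$, and zero for $x\notin E$. For $t\ge2d$ put
\[
f_1(t,x,v):=\int_0^{\tau_b}2Q^+(U^+,U^-)(t-\tau,x-\tau v,v)\,d\tau\ \le\ Wq.
\]
We claim that
\begin{equation}\label{once}
\Big\|\sup_{t\ge2d,\,x\in\Omega}|F-U^+-U^--\eps g_0-f_1|\Big\|\le Cn^2\eps^2.
\end{equation}
For $|v|<1/2$ the function in question equals $f$, and $f\le\bar r$. For $|v|\ge1/2$ the backward characteristic reaches $\partial\Omega$ at a nonnegative time. Duhamel's formula for \eqref{split} then leaves three errors.
\begin{itemize}
\item Collisions with at least one partner outside the beams contribute at most $\bar r$.
\item The terms $Q^+(U^\pm,U^\pm)$ have a majorant of norm $Cn^2\theta$, because the relative speeds are at most $2\theta$.
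\item The attenuation of $\eps g_0$ and $f_1$ contributes at most $(\eps g_0+Wq)\min\{1,\int_0^{\tau_b}\nu[F]\,d\tau\}$. Here $1/2\le|v|\le3$. Outside $\mathcal B$ the integral is at most $C(n\phi+\|\bar h\|)\le Cn\eps$, and $\|\eps g_0+Wq\|\le Cn\eps$. On $\mathcal B$ the norm of $\eps g_0+Wq$ is at most $Cn^2w$, by \eqref{coll}.
\end{itemize}
This proves \eqref{once}. Consequently $\nu^+=\eps+\nu[f_1]+O(n^2\eps^2)$ for $t\ge2d$. For $x\in E_k^1$ and $v\in V^+$ the backward characteristic stays in $E_k^2$, and $\tau_b=s-s_k^-+O(w+\theta)$. It remains to identify the contribution of $f_1$.

\emph{Step 2: Removal of the velocity spread.} For beam velocities $v_1,v_2$ near $e_j,-e_j$, let $S_{v_1v_2}:=4n^2a^+(v_1)a^-(v_2)$ in the bundle $j$, and zero elsewhere. Put $c=(v_1+v_2)/2$ and $R=|v_1-v_2|/2$. By \eqref{gain} and the convexity of $\Omega$, the integral $\int_0^{\tau_b}\nu[f_1]\,d\tau$ is the sum over $j$ of the averages over $v_1,v_2$ of $\int S_{v_1v_2}\,d\mathfrak m$. Here $\mathfrak m$ is the image of the measure $R|v-c-R\omega|\,d\tau\,d\tau'\,d\omega/4\pi$ on $(0,\tau_b)\times(0,2d)\times S^2$ under the map
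\[
(\tau,\tau',\omega)\mapsto\big(t-\tau-\tau',\ x-\tau v-\tau'(c+R\omega)\big).
\]

Regard $(x,v,c,R,\tau_b)$ as independent parameters, and note that $t$ only translates $\mathfrak m$. At $v=e_i$, $c=0$, $R=1$ the Jacobian of the map is $\tau'^2(1-\omega\cdot e_i)$, which is positive almost everywhere. Up to a set of arbitrarily small measure, the domain is then a finite union of disjoint compact boxes near which the map is a diffeomorphism. The same holds for nearby parameters. By the change of variables formula, $\mathfrak m$ is continuous in total variation at every such parameter value. The continuity is uniform for bounded $x$ and $\tau_b$, by compactness.

Since $S_{v_1v_2}\le4n^2$, and since $w,\theta$ are chosen after $n$, we may thus replace the parameters by $(\ell_k(s),e_i,0,1,(s-s_k^-)_+)$ at a cost of at most $\eps^2$. Now $\mathfrak m$ no longer depends on $j,v_1,v_2$. Averaging and summing give $\int S\,d\mathfrak m$. In polar coordinates this is $\int_{s_k^-}^s\mathcal N_k^+(t-s+s',s')\,ds'$, up to an error $O(w)$ if $s<s_k^-$. \qed

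\subsection{Proof of Lemma~\ref{lem:front}}\label{sec:front}

We drop the index $k$, and prove the upper bound for $a^+$ together with the lower bound for $a^-$. The other two bounds follow by reversing the orientation. We only consider characteristics that meet $E^1$. They stay in $E^2$, where $\chi=1$.

\emph{Step 1: Factorization.} At $t=0$ let $\tilde a^\pm$ be the point nearest to $a^\pm$ in the interval $[\Pd,\Pu]$, with the arguments from Definition~\ref{def:front}. Then $a^\pm=A^\pm\tilde a^\pm$ with $|\log A^\pm|\le1/n$. We continue this factorization to $t>0$ by solving
\[
DA^\pm=-\nu^\pm A^\pm,\qquad D\tilde a^\pm=-2n\langle a^\mp\rangle\tilde a^\pm,
\]
with inflow values $e^{-\eps c^\pm}$ and $1$. Then $0\le\tilde a^\pm\le1$, and $|\log A^\pm|\le2/n$ by \eqref{beam}. For $t\ge4d$, Lemma~\ref{lem:att} gives in $E^1$
\begin{equation}\label{A}
A^\pm=1-\alpha^\pm(t\mp s,s)+O(n^2\eps^2),\qquad|\log A^\pm|\le1/n.
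\end{equation}

\emph{Step 2: The phase.} Our barrier is modeled on the explicit solutions of the two-beam system \cite{Has}. Put $\beta^\pm(\xi):=\alpha^\pm(\xi,\sigma(\xi))$ for $\xi\ge6d$, and $\beta^\pm(\xi):=0$ otherwise. Then $0\le\beta^\pm\le Cn\eps$. Let
\[
\Delta(t):=\Delta_0+3t/n\ \text{ for }t\le7d,\qquad\Delta(t):=\max\{\delta/2,\ \Delta(7d)e^{-\eps(t-7d)/2}\}\ \text{ for }t\ge7d,
\]
and
\[
\psi:=n\Big(2s-2\sigma(0)+\int_0^{t-s}\beta^+-\int_0^{t+s}\beta^-\Big)-2n\big(\Delta(t)+H\big).
\]
By \eqref{ode},
\begin{equation}\label{psi}
\psi=2n\big(s-\sigma(t)-\Delta(t)-H\big)+O(n^2\eps),
\end{equation}
and the error vanishes at $t=0$. Since $\theta$ is chosen last,
\[
\pm D\psi=2n\big(1-\beta^\mp(t\pm s)\mp\dot\Delta+O(\eps^2)\big)\qquad\text{for }v\in V^\pm.
\]

The set $\{e^\psi>\eps^4\}$ lies in $E^1$. We claim that on this set
\begin{equation}\label{phase}
D\psi\le2n(1-2\eps^2)\langle A^-\rangle\ \text{ on }V^+,\qquad-D\psi\ge2n(1+\eps^2)\langle A^+\rangle\ \text{ on }V^-.
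\end{equation}
For $t<7d$ this follows from $\dot\Delta=3/n$ and $|\log A^\pm|\le2/n$. Let $t>7d$. Then $t\pm s\ge6d$, and \eqref{psi} gives
\[
s-\sigma(t\pm s)\ge\Delta-C\frac{\log n}n\ge\tfrac34\Delta.
\]
By \eqref{mono} and \eqref{A},
\[
\langle A^+\rangle\le1-\beta^+(t-s)-\tfrac34\eps\Delta+Cn^2\eps^2,\qquad\langle A^-\rangle\ge1-\beta^-(t+s)+\tfrac34\eps\Delta-Cn^2\eps^2.
\]
Since $\dot\Delta\ge-\eps\Delta/2$, $\Delta\ge\delta/2$ and $n^2\eps=o(\delta)$, the claim follows.

\emph{Step 3: Comparison.} Let $\overline a:=\Pu(\psi)$ and $\underline a:=\Pd(-\psi)=(1-\Phi-\eps^4)_+$, where $\Phi=\Phi(\psi)$. Recall that $\Phi'=-\Phi(1-\Phi)$. Where $\overline a<1$ we have $e^\psi>\eps^2$, and hence $\underline a\ge(1-2\eps^2)(1-\Phi)$. Where $\underline a>0$ we have $e^\psi>\eps^4$. Therefore \eqref{phase} gives
\[
D\overline a\ge-2n\langle A^-\rangle\,\underline a\,\overline a\ \text{ on }V^+,\qquad D\underline a\le-2n\langle A^+\rangle\,\overline a\,\underline a\ \text{ on }V^-.
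\]
The inequalities $\tilde a^+\le\overline a$ and $\tilde a^-\ge\underline a$ hold at $t=0$. They hold outside $E^1$, where $\overline a=1$ and $\underline a=0$. They also hold at the inflow points, because $\overline a=1$ near $s^-$ and $\tilde a^-=1$ at its inflow point.

Let $d_1(t)=\sup(\tilde a^+-\overline a)_+$ and $d_2(t)=\sup(\underline a-\tilde a^-)_+$. Where $\tilde a^+>\overline a$, we have
\[
D(\tilde a^+-\overline a)\le2n\langle A^-(\underline a-\tilde a^-)\rangle\,\overline a\le4nd_2.
\]
Likewise $D(\underline a-\tilde a^-)\le4nd_1$ where $\underline a>\tilde a^-$. Gronwall's inequality gives $d_1=d_2=0$. By \eqref{psi} and the bounds for $A^\pm$, there is a front of width $\Delta(t)+Cn\eps$ at $\sigma(t)$. This is at most the asserted width. \qed

\subsection{Proof of Lemma~\ref{lem:emit}}\label{sec:emit}

Let $G$ be the kernel \eqref{G} of $\alpha_k^+(\xi,\sigma_k)$. For $y\in\Omega$ it is supported in $\xi-2d\le t'\le\xi+d$. We show that, uniformly as $n\to\infty$,
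\begin{equation}\label{goal}
\iint GS\,dt'dy=\sum_{l\ne k}\frac{\eps\lambda_j}M\int G(t',\ell_l(\sigma_l))\,dt'+o(\eps).
\end{equation}
Here $\int G(t',y)\,dt'=\frac1{4\pi}\int_{s_k^-}^{\sigma_k}|e_i-\omega||\ell_k(s)-y|^{-2}ds$. So \eqref{goal} and its mirror image for $\alpha_k^-$ imply the lemma, by \eqref{K} and \eqref{cZ}.

\emph{Step 1: Localization.} Let $D_l:=\{x\in E_l^0:|s-\sigma_l|\le3\delta\}$. On $E_l^0\setminus D_l$ we have $S\le Cn^2e^{-2\sqrt n}$. The volume of $E\setminus\bigcup E_l^0$ tends to zero with $\kappa$, and $S\le4n^2$. Since $\int G\,dt'\le1/(\pi r)$ is integrable over $\Omega$, both regions contribute $o(\eps)$.

\emph{Step 2: The strength of a front.} Average the equation \eqref{beam} for $a^+$ over $V^+$, and integrate over $I\times D_l$, where $I\subset[\xi-2d,\xi+d]$ is an interval. The flux density through the left face of $D_l$ is $1+O(1/n)$. Through the right face it is $O(e^{-2\sqrt n})$, and through the lateral faces it is $O(\theta)$. The amount stored in $D_l$ is at most $6\delta|R_l|$. Together with \eqref{area} and $|\nu^+|\le Cn\eps$ this gives
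\begin{equation}\label{window}
\int_I\int_{D_l}S\,dy\,dt'=\frac{\eps\lambda_j}M\big(|I|+O(\delta)\big).
\end{equation}

\emph{Step 3: Distant cells.} Fix a small $r_0>0$, and let $r_l$ be the distance between the lines $\ell_l$ and $\ell_k$. Suppose that $r_l\ge r_0$. This includes all cells of the other bundles. On $\R\times D_l$ the kernel $G$ is bounded, and Lipschitz away from the graphs of $t_1,t_2$, with constants depending on $r_0$. Moreover $\operatorname{diam}D_l\le7\delta$.

Cut $[\xi-2d,\xi+d]$ into intervals of length comparable to $\sqrt\delta$. Only $O(1)$ of them meet the two graphs over $D_l$. Applying \eqref{window} to each interval, we get
\[
\int\!\!\int_{D_l}GS=\frac{\eps\lambda_j}M\Big(\int G(t',\ell_l(\sigma_l))\,dt'+O_{r_0}(\sqrt\delta)\Big).
\]

\emph{Step 4: Nearby cells.} The remaining cells lie in the bundle of $k$, and their axes belong to a lattice of spacing $w$. Their contribution to the sum in \eqref{goal} is at most $C\eps M^{-1}\sum_{0<r_l<r_0}r_l^{-1}\le C\eps r_0$.

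If $n^{-2}\le r_l<r_0$, we use $G\le C/(\zeta^2+r_l^2)$ and apply \eqref{window} to intervals of length comparable to $\delta$. This gives
\[
\int\!\!\int_{D_l}GS\le\frac{C\eps}M\Big(\frac1{r_l}+\frac\delta{r_l^2}\Big).
\]
The sum of these terms is at most $C\eps(r_0+\delta\log n)$.

The cells with $r_l<n^{-2}$, including the cell $k$ itself, contribute at most
\[
4n^2\int_{E\cap\{r\le2n^{-2}\}}\frac{dy}{\pi r}\le Cn^2(\phi n^{-2}+w)=o(\eps).
\]
Here the term $w$ accounts for the boundedly many cells with $r_l\le2w$. Letting first $n\to\infty$ and then $r_0\to0$ proves \eqref{goal}. \qed

\section{Proof of the multiplicity and chaos results}

We use the Kakutani--Fan--Glicksberg theorem \cite{Gli}. It states that a set-valued self-map of a nonempty compact convex subset of a Hausdorff locally convex space has a fixed point, provided its graph is closed and its values are nonempty and convex. In this section the error $\eta$ in Proposition~\ref{prop:net} is taken as small as we need.

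\subsection{Proof of Theorem~\ref{thm:steady}}

Take $m=1$. Choose $X$ satisfying (A2) and $J$ disjoint compact intervals in $B$ at whose endpoints $X$ points strictly inward. Fix one of these intervals, $B'$, and let $\cP':=\{\sigma\in\cP:Y(\sigma)\in B'\}$. For small $\eta$, the curves in Lemma~\ref{lem:sync} cannot leave the compact convex set $\cP'$.

We first hold the fronts at rest by adjusting the inflow, and then show that the adjustment vanishes. Let $\cC_0$ be the set of $(U,f)\in\cC$ with
\[
|v\cdot\nabla_xU|+|v\cdot\nabla_xf|\le\nu[\bar F]\bar F+Q^+(\bar F,\bar F).
\]
It is convex and weakly compact. Given $(u,\sigma)\in\cC_0\times\cP'$, compute $\alpha_k^\pm(s)$ from the time-independent emission rate of $u$, and put $\Lambda_k:=(\alpha_k^--\alpha_k^+)(\sigma_k)$. Then $|\Lambda_k|\le Cn\eps$. Let $\tilde g\le g$ be obtained from \eqref{g} by replacing $\eps c_i^\pm$ with $\eps c_i^\pm+(\pm\Lambda_k)_+$ in the cell $k$.

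Let $\tilde u=(\tilde U,\tilde f)$ solve the linear stationary problems
\[
v\cdot\nabla_x\tilde U=-\nu[F]\tilde U,\qquad v\cdot\nabla_x\tilde f=Q^+(F,F)-\nu[F]\tilde f,
\]
with inflow values $\tilde g$ and $0$. Let $\tilde\sigma$ be the point of $\cP'$ nearest to $\sigma+\Lambda$. The comparison argument in Appendix~\ref{appA} gives $\tilde u\in\cC_0$, even for arbitrary $u\in\cC$, so $\cC_0$ is nonempty. The averaging argument there shows that weak convergence in $\cC_0$ implies strong convergence of $\nu[F]$, $S$ and $\Lambda$, and weak convergence of $Q^+(F,F)$. Hence the map $(u,\sigma)\mapsto(\tilde u,\tilde\sigma)$ is continuous, and it has a fixed point.

At the fixed point $u$ is a stationary solution of \eqref{split} with datum $\tilde g$. The proofs of Lemmas~\ref{lem:att}--\ref{lem:emit} use about the exponents $\eps c_i^\pm$ only that they are constant in each cell and lie in $[0,Cn\eps]$. So they apply to $\tilde g$, with $\cZ$ replaced by $\cZ-\Lambda/(2\eps)$. By the choice of $\Lambda$, the constant $\sigma_k$ solves the corresponding equation \eqref{ode}. Lemma~\ref{lem:front} with $\Delta_0=4d$ and large $t$ shows that $u\in\cK(\sigma)$. Lemma~\ref{lem:emit} then gives
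\[
\frac\Lambda{2\eps}=\cZ(\sigma)+\mathsf e\qquad\text{with }|\mathsf e|_\infty\le\rho.
\]

The integral curve of $\cZ+\mathsf e$ starting at $\sigma$ stays in $\cP'$, so $\Lambda$ lies in the tangent cone of $\cP'$ at $\sigma$. Since $\tilde\sigma=\sigma$, it also lies in the normal cone. Therefore $\Lambda=0$ and $\tilde g=g$. By \eqref{obs}, $\Pi F$ is within $O(\delta)$ of $B'$. Hence the $J$ stationary solutions obtained in this way are distinct. \qed

\subsection{Proof of Theorem~\ref{thm:chaos}}

Let $o_0=-\frac12$, $o_1=\frac12$ and $N_j=[o_j-\frac3{10},o_j+\frac3{10}]\times[-1,1]$. Define the horseshoe map
\[
\Psi(y_1,y_2):=\big(4(y_1-o_j),\ \tfrac14y_2+o_j\big)\qquad\text{on }N_j,\quad j=0,1.
\]
It is an orientation-preserving embedding of two disjoint discs into $(-2,2)^2$. Hence it extends to a diffeomorphism that is isotopic to the identity through maps with compact support in $(-2,2)^2$. Suspend this isotopy in a solid torus in $\R^3$ and extend the vector field. We obtain a smooth $X$ satisfying (A2) and a number $h\in(0,\frac1{10})$ with two properties. First, $X=(0,0,1)$ on $[-2,2]^2\times[-h,h]$. Second, the time-one map of $X$ sends $(y,0)$ to $(\Psi(y),0)$ for $y\in N_0\cup N_1$. We apply Sections~\ref{sec:data} and~\ref{sec:real} to this field. Below, the constants in $O(\eta)$ depend only on $X$.

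\emph{Step 1: Coordinates.} Extend $\iota$ to $\R^{NM}$ by moving all fronts of a bundle together. Then $\cP=\cP_0+\iota B$ with the compact convex set $\cP_0=\cP\cap\{Y=0\}$. The set $\cK(\sigma)$ is a nonempty order interval $[u_\sigma^-,u_\sigma^+]$, whose endpoints depend continuously on $\sigma$ in the norm of $L^2$. Its elements are the states
\[
u(\sigma,\Theta):=u_\sigma^-+\Theta(u_\sigma^+-u_\sigma^-),\qquad0\le\Theta\le1,
\]
with componentwise multiplication. The pairs of functions $\Theta$ form a weak-$*$ compact convex subset of $L^\infty$, and $u(\sigma,\Theta)\in\cC$ is continuous in $(\sigma,\Theta)$.

\emph{Step 2: Periodic sequences.} Let $(j_l)$ have period $l_0$. For $l\in\Z/l_0\Z$ consider the unknowns
\[
y^l\in N_{j_l},\qquad\sigma_0^l\in\cP_0,\qquad\Theta^l,\qquad\tau^l\in[1-h,1+h].
\]
Start from $\sigma^l=\sigma_0^l+\iota(y^l,0)$ and $u(\sigma^l,\Theta^l)$, and solve \eqref{split} and \eqref{ode} for the time $T\tau^l$. By \eqref{invariance} we arrive at a point $\check\sigma^l=\check\sigma_0^l+\iota\check y^l$ with $\check\sigma_0^l\in\cP_0$, and at a state $\check u^l\in\cK(\check\sigma^l)$. Both depend continuously on the unknowns. By \eqref{pseudo} and Gronwall's inequality,
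\[
\check y^l=(\Psi(y^l),\tau^l-1)+O(\eta).
\]

Define new values of the unknowns by
\[
\tau^l\leftarrow\tau^l-\check y_3^l,\qquad y_1^l\leftarrow y_1^l+\tfrac14(y_1^{l+1}-\check y_1^l),\qquad y_2^{l+1}\leftarrow\check y_2^l,\qquad\sigma_0^{l+1}\leftarrow\check\sigma_0^l,
\]
and let the new $\Theta^{l+1}$ be any $\Theta$ with $u(\check\sigma^l,\Theta)=\check u^l$. Up to $O(\eta)$ the first three new values are $1$, $o_{j_l}+\frac14y_1^{l+1}$ and $o_{j_l}+\frac14y_2^l$. Since $|y_1^{l+1}|\le\frac45$, they lie in the prescribed ranges.

This set-valued map has a closed graph and nonempty convex values, so it has a fixed point. There $\check y^l=(y^{l+1},0)$. Hence $\check\sigma^l=\sigma^{l+1}$ and $\check u^l=u(\sigma^{l+1},\Theta^{l+1})$. The pieces therefore join to a periodic solution $F$. With $t_0=0$ and $t_{l+1}=t_l+T\tau^l$, it satisfies
\begin{equation}\label{itin}
t_{l+1}-t_l=T(1+O(\eta)),\qquad\Pi F(t_l+T\tau)=(y^l,\tau)+O(\eta)\quad\text{for }0\le\tau\le h.
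\end{equation}
In particular $F$ is not stationary.

\emph{Step 3: The invariant set.} By uniqueness and Lemma~\ref{lem:flow}, equation \eqref{BE} defines a continuous semiflow on the compact set $\{U+f:(U,f)\in\cC\}$. Choose one solution from Step~2 for each periodic sequence, and let $\mathcal A$ be the closure of the union of their orbits. Let $\mathcal D_j$ be the closed $\frac1{10}$-neighborhood of $N_j\times\{0\}$. Approximate an arbitrary sequence by periodic ones and extract a diagonal subsequence of the solutions and of the times $t_l$. This proves (i).

\emph{Step 4: Entropy.} Let $F,F'$ be two solutions from Step~2 with $|\Pi F-\Pi F'|\le\eta$ on $[0,2l_1T]$. We show that $j_l=j_l'$ for $0\le l<l_1$. Suppose that $|t_l-t_l'|\le hT$, which is true for $l=0$. Evaluate \eqref{itin} for both solutions at the later of the two times. Since $\dist(N_0,N_1)=\frac25$, we get $j_l=j_l'$. The third component gives $t_l-t_l'=O(\eta T)$. Hence $|t_{l+1}-t_{l+1}'|\le hT$, and the induction continues.

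The map $\Pi$ is uniformly continuous on $\mathcal A$. So there are $2^{l_1}$ orbit segments of length $2l_1T$ that are pairwise separated by a distance independent of $l_1$. The topological entropy is thus at least $(\log2)/(2T)$. If Step~2 produced only finitely many orbits, then $\mathcal A$ would be their union and would have zero entropy. This proves (ii). \qed

\appendix

\section{Collision estimates and proof of Lemma~\ref{lem:flow}}\label{appA}

\emph{Collision estimates.} By \eqref{gain} and conservation of energy, for $G,H,\zeta\ge0$,
\[
\|\zeta\,Q^+(G,H)\|\le\|G\|\|H\|\ \sup_{c\in\R^3,\,R>0}\ 2R\int_{S^2}e^{-|c-R\omega|^2}\zeta(c+R\omega)\,\frac{d\omega}{4\pi}.
\]
For a unit vector $e$, the variable $R\omega\cdot e$ is uniformly distributed on $[-R,R]$. By Newton's theorem, the mean of $|v-v_0|^{-1}$ over a sphere of radius $R$ is at most $1/R$. Therefore
\begin{equation}\label{coll}
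\|\zeta\,Q^+(G,H)\|\le\|G\|\|H\|\cdot\begin{cases}\sqrt\pi&\text{if }\zeta=1,\\ b&\text{if }\zeta\text{ is the indicator of a slab of thickness }b,\\ 2&\text{if }\zeta=|v-v_0|^{-1}.\end{cases}
\end{equation}

\emph{Boundedness.} This is Carleman's argument \cite{Car}. By \eqref{hbar},
\[
\bar F\le\bar g+\eps g_0+h_0+\nu_0^{-1}Q^+(\bar F,\bar F),\qquad\|\bar F\|<\infty.
\]
Put $H=e^{|v|^2}\bar F$. By \eqref{coll}, the Newtonian potential of $H$ is bounded. So are its integrals over almost all planes with a given normal, uniformly in the normal. Carleman's representation
\[
Q^+(H,H)(v)=C\int\frac{H(v')}{|v-v'|}\Big(\int_{v+(v'-v)^\perp}H\Big)dv'
\]
now shows that $e^{|v|^2}Q^+(\bar F,\bar F)\le Q^+(H,H)$ is bounded. Hence $H$ is bounded. In particular $\cC$ is a bounded closed convex subset of $L^2$, so it is weakly compact and metrizable.

\emph{Existence and uniqueness.} For $u\in\cC$ we have $\nu[F]\ge\nu_0$, and $\nu[F]\le n^2$ for $|v|\le3$. Moreover $v\cdot\nabla_x\hat f+\nu_0\hat f\ge Q^+(F,F)$. Freeze $\nu[F]$ and $Q^+(F,F)$ in \eqref{split} along a given $\cC$-valued function on $[0,t_0]$, and solve the linear equations with initial value in $\cC$. By comparison along characteristics, the solution is again $\cC$-valued.

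Suppose that two inputs differ by at most $e(v)$. Then the outputs differ by at most
\[
C\min\{t_0,d/|v|\}\big(Q^+(\bar F,e)+(1+|v|)\bar F\,\|e\|\big).
\]
By \eqref{coll} and dominated convergence, the norm of this function is at most $\frac12\|e\|$ if $t_0$ is small, depending only on $\bar F$. The contraction principle and iteration in time give a global solution in $\cC$. The same estimate, with a common majorant in place of $\bar F$, proves uniqueness in the class of Definition~\ref{def:sol}.

\emph{Continuity.} We use the averaging lemma \cite{GLPS}. If $F_j$ and $DF_j$ are bounded in $L^2$, then $\int F_j\zeta\,dv$ is relatively compact in $L^2_{\rm loc}$ for every bounded, compactly supported $\zeta(v)$. The same holds for time-independent $F_j$. By the Gaussian bounds above, this applies to both components of our solutions. It holds up to the boundary and for $\zeta$ of polynomial growth.

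Let the initial states converge weakly, and pass to a subsequence along which the solutions converge weakly. Then $\nu[F_j]$ converges strongly. For a smooth, compactly supported test function, the $v_*$-integral in \eqref{gain} converges strongly as well. Hence $Q^+(F_j,F_j)\rightharpoonup Q^+(F,F)$, and we can pass to the limit in Duhamel's formula. By uniqueness the whole sequence converges. The bounds on $DU_j$ and $Df_j$ make the solutions weakly equicontinuous in time. This gives the joint continuity of the semiflow. \qed

\section{Realization of vector fields by front systems}\label{appB}

We prove Proposition~\ref{prop:net}. Let $\varsigma(s):=(1+s^2)^{-1/2}$. We first realize $X$ by a network
\begin{equation}\label{net}
u_i'=-u_i+\vartheta_i+\sum_{j\ne i}W_{ij}u_{ij},\qquad u_{ij}'=-u_{ij}+\varsigma(u_j),\qquad1\le i\ne j\le N_0,
\end{equation}
using a matrix $W$ that is almost of low rank, cf.\ \cite{Vak,GV}. We then realize \eqref{net} by a front system.

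\emph{Step 1: Choice of the network.} Since $\varsigma$ is continuous and not a polynomial, the functions $\varsigma(A\cdot y+\vartheta)$ span a dense subspace of the continuous functions on any compact subset of $\R^m$ \cite{LLPS}. Given a small $\mu>0$, choose $A_j,C_j\in\R^m$ and $\vartheta_j\in\R$ with
\begin{equation}\label{approx}
\Big|\sum_{j=1}^{N_0}C_j\varsigma(A_j\cdot y+\vartheta_j)-y-2\mu X(y)\Big|\le\mu^2\qquad\text{for }\dist(y,B)\le1.
\end{equation}
By adding terms with $C_j=0$, we may assume that $N_0>m$, that $A_1,\dots,A_m$ is the standard basis, and that $\vartheta_1=\dots=\vartheta_m=0$.

Let $\gamma>0$ be small, depending on all these choices. Splitting each nonzero term into many equal parts changes neither $\max|A_j|$ nor $\sum|C_j|$. So we may assume $|A_j\cdot C_j|\le\gamma$. Choose $W_{ij}\ne0$ with $\sum_{j\ne i}|W_{ij}-A_i\cdot C_j|\le\gamma$ for all $i$.

\emph{Step 2: Dynamics of the network.} Let $A$ be the matrix with rows $A_i$. Put $u=(u_i)$, $\zeta_i=\sum_{j\ne i}W_{ij}u_{ij}$ and $\mathcal H=\sum_jC_j\varsigma(u_j)$. A curve that solves \eqref{net} up to a sufficiently small error satisfies
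\[
u'=-u+\vartheta+\zeta+O(\gamma),\qquad\zeta'=-\zeta+A\mathcal H+O(\gamma)
\]
in the maximum norm. Here the constants may depend on $\mu$ but not on $\gamma$. Let $y$ and $\tilde y$ be the first $m$ components of $u$ and $\zeta$, and define
\[
Y:=\tfrac12(y+\tilde y),\qquad D_1:=\zeta-A\tilde y,\qquad D_2:=u-\vartheta-Ay,\qquad D_3:=\tilde y-y.
\]
Up to errors $O(\gamma)$,
\[
D_1'=-D_1,\qquad D_2'=-D_2+D_1,\qquad D_3'=-2D_3+\mathcal H-y,\qquad Y'=\tfrac12(\mathcal H-y).
\]
By \eqref{approx}, $|\mathcal H-y-2\mu X(y)|\le\mu^2+O(|D_2|_\infty)$.

Define $\iota$ by $(\iota h)_i=A_i\cdot h$ and $(\iota h)_{ij}=A_i\cdot h/((N_0-1)W_{ij})$. Adding $\iota h$ increases $Y$ by $h$ and leaves $D_1,D_2,D_3$ unchanged. It also leaves $D_4:=(u_{ij}-(\iota Y)_{ij})_{ij}$ unchanged. Moreover $D_4'+D_4$ is bounded whenever $Y$ and $Y'$ are. Let
\[
\cQ:=\{Y\in B,\ |D_1|_\infty\le c_1\gamma,\ |D_2|_\infty\le c_2\gamma,\ |D_3|\le c_3\mu,\ |D_4|_\infty\le c_4\}.
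\]

We choose $c_3$ large, depending only on $X$ and $B$, and then $\mu$ small. Next we choose $c_1$ and then $c_2$ large, then $\gamma$ small, and finally $c_4$ large. Near $\cQ$ we then have $|Y'-\mu X(Y)|\le C\mu^2\le\mu\eta$, with $C$ depending only on $X$ and $B$. By (A2) and the equations above, the velocity points strictly inward whenever one of the five constraints is active. Hence $\cQ$ is forward invariant.

The set $\cQ$ is compact and convex, and $\cQ=\cQ_0+\iota B$ with $\cQ_0=\cQ\cap\{Y=0\}$. The set $\cQ_0$ contains the point $u=\vartheta$, $u_{ij}=0$. It remains to find a configuration whose front field is, in suitable affine coordinates, arbitrarily close to \eqref{net} on a compact neighborhood of $\cQ$.

\emph{Step 3: The lines.} Choose points $P_1,\dots,P_{N_0}$ in a horizontal plane, very close to one interior point of $\Omega$. We require that no three are collinear and that their mutual distances are distinct. Let $L_i(s)=P_i+se_3$, where $e_3$ is now the vertical unit vector, and put
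\[
P_{ij}:=P_i+\sign(W_{ij})\,|P_i-P_j|\,e_3\in L_i\cap\Omega.
\]
The points $P_i$ and $P_{ij}$ are all distinct. The line from $P_{ij}$ to $P_j$ has a unit direction $e_{ij}$ that makes an angle of $45^\circ$ with the horizontal plane. It contains none of the other points $P_{i'}$, $P_{i'j'}$.

Let $e_{ij}^\perp$ be a unit vector orthogonal to $e_3$ and $e_{ij}$. For small $r>0$ set $L_{ij}(s):=P_{ij}+re_{ij}^\perp+se_{ij}$. To the lines $L_i$ and $L_{ij}$ we assign the weights and coordinates
\[
\lambda_i=2\sqrt2\,\pi r^3,\qquad\lambda_{ij}=8\pi r|W_{ij}|,\qquad z_i=\sqrt2\,ru_i,\qquad z_{ij}=\sqrt2\,(-r+r^2u_{ij}).
\]

\emph{Step 4: The front field.} Let $(u_i,u_{ij})$ range over a fixed compact set. As $r\to0$, a front approaches another line in only two cases:
\[
\dist(L_j(z_j),L_{ij})=\frac r{\varsigma(u_j)},\qquad\dist(L_{ij}(z_{ij}),L_i)=\frac r{\varsigma(1-ru_{ij})}.
\]
In both cases the point of approach stays away from the ends of that line's chord and from its own front. By \eqref{fullline}, the corresponding term $K$ equals $\pm1/(2\pi\dist)$ plus a function of $(\sigma,y)$ that is Lipschitz uniformly in $r$. The sign is $+$ in the first case and $\sign(W_{ij})$ in the second. All other terms $K$ and $\Gamma$ in \eqref{Z} are uniformly Lipschitz as well.

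The positions $z_i$ vary by $O(r)$, and the positions $z_{ij}$ vary by $O(r^2)$. After multiplication by the weights, the Lipschitz terms are therefore constant up to $O(r^2)$ in $Z_i$, and constant up to $O(r^3)$ in $Z_{ij}$. Since $\varsigma'(1)=-2^{-3/2}$, we obtain
\begin{align*}
Z_i&=b_i+\text{const}+\sqrt2\,r\Big(-u_i+\sum_{j\ne i}W_{ij}u_{ij}\Big)+O(r^2),\\
Z_{ij}&=b_{ij}+\text{const}+\sqrt2\,r^2\big(-u_{ij}+\varsigma(u_j)\big)+O(r^3).
\end{align*}
Choose $b_i$ and $b_{ij}$ so that the constant terms add up to $\sqrt2\,r\vartheta_i$ and $0$, respectively. In the coordinates $(u_i,u_{ij})$ the front field is then \eqref{net} up to $O(r)$.

Fix $r$ small. Finally, make the lines pairwise disjoint by arbitrarily small generic translations. On our compact set no front lies on another line, so this changes the front field arbitrarily little. Proposition~\ref{prop:net} now follows from Step~2 with a sufficiently small $\gamma_0$. \qed

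\end{document}
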